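\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RG}{\texttt{RGMIS}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\title{A Polynomial Worst-case Analysis of\\ Recursive Randomized Greedy MIS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recursive randomized greedy algorithm for maximal independent set (MIS) when it is started from a worst-case vertex. Yoshida, Yamamoto, and Ito (2009) bounded its expected cost from a \emph{random} vertex. From a fixed vertex of a graph of maximum degree $\Delta$, the best known bound was exponential in $\Delta$, and a polynomial bound was recently obtained for trees. We prove that, from every vertex of every graph, the algorithm makes $O(\Delta^6)$ recursive calls in expectation, on $O(\Delta^4)$ distinct vertices. This proves a conjecture of Nguyen and Onak (2008) in a strong form. For trees we determine the worst case to be $\Theta(\Delta^2)$. We also show that the quadratic bound fails in general: some graphs require $\Omega(\Delta^{2.56})$ calls.

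Our analysis localizes the potential-function argument of Dalirrooyfard, Makarychev, and Mitrovi\'c (2026) to the part of the graph that the algorithm touches. A second, quadratic potential then bounds the size of that part in terms of its own square root.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite simple graph of maximum degree at most $\Delta$. A \emph{maximal independent set} (MIS) is a set of pairwise non-adjacent vertices that is maximal under inclusion. The \emph{randomized greedy MIS} is built by scanning the vertices in a uniformly random order $\pi$ and keeping each vertex that has no previously kept neighbor. Nguyen and Onak~\cite{NO08} observed that membership in this set can be decided by a local recursion, and they bounded its expected cost by $2^{O(\Delta)}$. They also proposed the pruned recursion in Algorithm~\ref{alg:rgmis}, and conjectured that its cost grows only quasi-polynomially in $\Delta$.

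\begin{algorithm}[h]
\begin{algorithmic}[1]
\Statex \textbf{function} $\RG(u,\pi)$
\For{each neighbor $z$ of $u$ with $\pi(z)<\pi(u)$, in increasing order of $\pi(z)$}
  \If{$\RG(z,\pi)=\textsc{true}$} \Return \textsc{false} \EndIf
\EndFor
\State \Return \textsc{true}
\end{algorithmic}
\caption{Deciding whether $u$ is in the greedy MIS. Answers are not cached.\label{alg:rgmis}}
\end{algorithm}

Yoshida, Yamamoto, and Ito~\cite{YYI09} settled the average case: from a uniformly random vertex, Algorithm~\ref{alg:rgmis} makes at most $|E|/|V|$ recursive calls in expectation. Dalirrooyfard, Makarychev, and Mitrovi\'c~\cite{DMM26}, building on their analysis of Pruned Pivot~\cite{DMM24}, gave a short supermartingale proof. They showed that if the algorithm is run from all vertices, then each directed edge carries at most $1/2$ calls in expectation.

Much less is known for a fixed starting vertex. Kapralov, Mitrovi\'c, Norouzi-Fard, and Tardos~\cite{KMNT20} showed that the cost can be $\Omega(\Delta^{2-\varepsilon})$; as noted in~\cite{DMMR26}, their bound applies to Algorithm~\ref{alg:rgmis} on trees. Behnezhad~\cite{Beh21} pointed out the difficulty of the analogous question for a fixed edge in greedy matching. Very recently, Dalirrooyfard, Makarychev, Mitrovi\'c, and Ramachandran~\cite{DMMR26} proved a bound of $\Delta^{O(1)}$ for \emph{trees}. For general graphs, to our knowledge, $2^{O(\Delta)}$ has remained the best bound in terms of $\Delta$. Two related results do not address this question. Ghaffari~\cite{Gha22} gave a local algorithm with $\mathrm{poly}(\Delta)\log n$ queries for a different MIS, where $n=|V|$. Mitrovi\'c and Sheu~\cite{MS26} showed that Algorithm~\ref{alg:rgmis} has recursion \emph{depth} $O(\log n)$ with high probability.

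\subsection{Our contribution}

Our main result is a polynomial bound with no assumption on the graph or on the starting vertex. Throughout, the top-level invocation is not counted as a recursive call.

\begin{theorem}\label{thm:main}
Let $G$ have maximum degree at most $\Delta$, let $v$ be any vertex, and let $\pi$ be a uniformly random order. In expectation, $\RG(v,\pi)$ makes at most $\Delta^6+3\Delta^2$ recursive calls, and $\RG$ is invoked on at most $\Delta^4+3$ distinct vertices.
\end{theorem}

The second bound is the relevant one when answers are cached. Applying the theorem to the line graph gives the following.

\begin{corollary}
For every edge, the recursive oracle for randomized greedy maximal matching makes $O(\Delta^6)$ recursive calls in expectation.
\end{corollary}

One ingredient is a local form of the main theorem of~\cite{DMM26}, which is the special case $U=V$ below.

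\begin{theorem}\label{thm:local}
Let $U\subseteq V$, and run $\RG(u,\pi)$ for every $u\in U$. Call a vertex \emph{touched} if it is in $U$ or is adjacent to a vertex on which $\RG$ is invoked. For every directed edge $(a,b)$, the expected number of times $\RG(b,\pi)$ directly invokes $\RG(a,\pi)$ is at most
\[
\tfrac12\,\Pr[\text{$a$ or $b$ is touched}].
\]
\end{theorem}

Given the lower bound of~\cite{KMNT20}, it is natural to ask whether the true worst case is quadratic. The answer is yes for trees and no in general.

\begin{theorem}\label{thm:trees}
On a tree of maximum degree at most $\Delta$, $\RG(v,\pi)$ makes at most $\Delta^2+1$ recursive calls in expectation, for every $v$. For some such trees and some $v$, it makes $\Omega(\Delta^2)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\beta=(1+\sqrt{17})/2>2.56$. There are graphs of maximum degree at most $\Delta$ with a vertex $v$ for which $\RG(v,\pi)$ makes $\Omega(\Delta^\beta)$ recursive calls in expectation.
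\end{theorem}

We do not determine the optimal exponent for general graphs. Our results place it in $[\beta,6]$ for recursive calls, and in $[2,4]$ for distinct vertices.

\paragraph{Approach.}
A vertex with many surviving neighbors is likely to be eliminated soon. This principle underlies~\cite{BFS12,FN18,DMM26,DMMR26}. For a fixed $v$, we need it to hold \emph{conditioned on the recursion reaching the vertex}, and in a graph with cycles this conditioning can bias the neighborhood. We avoid the problem by tracking the weaker event that the recursion touches a small set of vertices. This event does not depend on the exact ranks inside the set, and it passes from an MIS vertex to the neighbors it eliminates.

Let $M$ be the expected number of called vertices, and $\cE$ the expected number of edges with a touched endpoint. Theorem~\ref{thm:local} bounds the expected number of calls by $\cE$, and clearly $\cE\le\Delta^2M$. We prove that $M\le1+\Delta\sqrt{1+\cE}$, and Theorem~\ref{thm:main} follows.

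\section{Counting Recursive Calls using Touched Sets}\label{sec:setup}

The algorithm uses only the relative order of the ranks. We may therefore take the ranks $\pi(u)$ to be independent exponential random variables of mean $1$, which we think of as times. We ignore ties, which have probability zero. Let $I$ be the greedy MIS, and let $N(\cdot)$ and $N[\cdot]$ denote open and closed neighborhoods. Define
\[
\tau(u)=\min\{\pi(z): z\in I\cap N[u]\},\qquad \tau(S)=\min_{u\in S}\tau(u).
\]
Then $\tau(u)\le\pi(u)$, with equality exactly when $u\in I$. A call on $u$ directly invokes exactly those neighbors $z$ with $\pi(z)\le\tau(u)$.

A vertex $u$ is \emph{alive} at time $t$ if $\tau(u)\ge t$. Let $\alpha_S(t)$ be the indicator that all vertices of $S$ are alive at time $t$. In subscripts we list the elements of a set without braces. A process $W(t)$ is \emph{predictable} if $W(t)$ is determined by the set of vertices of rank less than $t$ together with their ranks. For example, $\alpha_S$ is predictable.

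It helps to picture a call on $u$ as moving a \emph{cursor} from $0$ towards $\pi(u)$. When the cursor reaches the rank of a neighbor, that neighbor is called, and the cursor stops if the answer is \textsc{true}. Every call on $u$ thus sweeps exactly the interval $[0,\tau(u)]$.

Fix a set $U$ of \emph{roots}, and run the algorithm on them in a fixed order. Let $C$ be the set of vertices on which $\RG$ is invoked, including the roots.

\begin{definition}[Touched set]
A vertex $z$ is \emph{touched at level $t$} if $z\in U$ or the cursor of some neighbor of $z$ reaches $t$. We write $\chi_S(t)$ for the indicator that some vertex of $S$ is touched at level $t$.
\end{definition}

The function $\chi_S$ is nonincreasing, and being touched at level $0$ is the notion used in Theorem~\ref{thm:local}. Also, $z\in C$ if and only if $\chi_z(\pi(z))=1$. Such a vertex moves its own cursor up to $\tau(z)$, which gives the following.

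\begin{observation}\label{obs:pass}
If $z\in I$ is touched at level $\pi(z)$, then so is every neighbor of $z$.
\end{observation}

The process $\chi_S$ is not predictable. Instead, it has the usual property of decision trees: whether a variable is read does not depend on its value.

\begin{claim}\label{cl:touch}
Let $\pi$ and $\pi'$ differ only at $z$, with $\pi(z),\pi'(z)\ge t$. If $z\notin U$, then the two executions coincide up to the first moment at which the cursor of a neighbor of $z$ reaches $t$, and they coincide entirely if there is no such moment. For every $z$ and every $S\ni z$, the value of $\chi_S(t)$ is the same under $\pi$ and $\pi'$.
\end{claim}

\begin{proof}
Let $z\notin U$. Before the moment in question, $z$ is not called, and its rank is compared only with cursors smaller than $t$. So the executions coincide until then. If that moment occurs, then $\chi_S(t)=1$ in both executions. Otherwise the executions are identical. Finally, if $z\in U$, then $\chi_S(t)=1$ always.
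\end{proof}

The next claim expresses the memorylessness of the ranks.

\begin{claim}\label{cl:clock}
Let $H(t)\ge0$ be a process such that, for each $t$, changing $\pi(z)$ within $[t,\infty)$ does not change $H(t)$. Then
\[
\E[H(\pi(z))]=\int_0^\infty\E\big[\one[\pi(z)\ge t]\,H(t)\big]\,dt .
\]
\end{claim}

\begin{proof}
Fix all other ranks, and let $h(t)$ be the value of $H(t)$ when $\pi(z)\ge t$. Both sides equal $\int_0^\infty e^{-t}h(t)\,dt$.
\end{proof}

By Claim~\ref{cl:touch}, we may take $H=W\chi_S$ for any predictable $W\ge0$ and any $S\ni z$. Integrals without limits are over $[0,\infty)$, and we omit the argument $t$ inside them.

We now show that each alive neighbor eliminates a set at rate $1$, even if we count only the outcomes in which the set is touched. Note that on the right-hand side it suffices for the neighbor to be touched.

\begin{claim}\label{cl:kill}
For every nonempty $S\subseteq V$ and every predictable $W\ge0$,
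\[
\E\big[W(\tau(S))\,\chi_S(\tau(S))\big]\ \ge\ \sum_{z\in N[S]}\int\E\big[W\,\alpha_{S\cup\{z\}}\,\chi_{S\cup\{z\}}\big]\,dt .
\]
\end{claim}

\begin{proof}
For $z\in N[S]$, consider the event $\alpha_{S\cup\{z\}}(\pi(z))=1$. On this event $z\in I$ and $\tau(S)=\pi(z)$, so the events for different $z$ are disjoint. On it we also have $\chi_{S\cup\{z\}}(\pi(z))=\chi_S(\pi(z))$, by Observation~\ref{obs:pass}. Hence the left-hand side is at least $\sum_z\E[(W\alpha_{S\cup\{z\}}\chi_{S\cup\{z\}})(\pi(z))]$. Apply Claim~\ref{cl:clock} to each term.
\end{proof}

\section{Bounding the Number of Query Paths}\label{sec:paths}

In this section, we prove Theorem~\ref{thm:local}. We use the query and dangerous paths of~\cite{DMM26} and the same accounting, in continuous time. The new point is that a path is counted only while its last edge is touched.

All paths are simple. A path $(u_1,\dots,u_k)$ is a \emph{query path} if $\pi(u_i)\le\tau(u_{i+1})$ for all $i<k$. The ranks increase along a query path. The direct calls from $b$ to $a$ correspond bijectively to the query paths that begin with $(a,b)$ and end in $U$.

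\begin{definition}[Dangerous path]
Let $P=(u_1,\dots,u_k)$ with $k\ge2$, and write $y=u_{k-1}$ and $z=u_k$. Put $s_P=\pi(u_{k-2})$, or $s_P=0$ if $k=2$, and put $e_P=\min\{\pi(y),\tau(z)\}$. The path $P$ is \emph{dangerous} at time $t$ if $(u_1,\dots,u_{k-1})$ is a query path and $s_P<t\le e_P$. We write $D_P(t)$ for the indicator of this event.
\end{definition}

The process $D_P$ is predictable, and $D_P(t)=1$ implies $\pi(y),\pi(z)\ge t$. If $P$ is a query path, then $D_P(\pi(y))=1$. Define
\[
b_P=\Pr\big[P\text{ is dangerous at some time, and }\chi_{y,z}(s_P)=1\big],
\qquad
q_P=\int\E[D_P\,\chi_{y,z}]\,dt .
\]

\begin{claim}\label{cl:evolution}
We have $b_P\ge2q_P+\sum_wb_{Pw}$, where $Pw$ ranges over the extensions of $P$ by one vertex $w$.
\end{claim}

\begin{proof}
For each extension, let $r_w=\int\E[D_P\,\alpha_w\,\chi_{y,z,w}]\,dt$.

\paragraph{How $P$ stops being dangerous.} Consider the following events.
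\begin{itemize}
\item $(D_P\chi_{y,z})(\pi(y))=1$. Here $e_P=\pi(y)$. By Claim~\ref{cl:clock}, the probability is $q_P$.
\item $(D_P\chi_{y,z})(\pi(z))=1$. Here $e_P=\pi(z)$, and the probability is again $q_P$.
\item $(D_P\alpha_w\chi_{y,z,w})(\pi(w))=1$, for an extension $Pw$. Here $w\in I$, so $e_P=\tau(z)=\pi(w)$. Observation~\ref{obs:pass} gives $\chi_{y,z}(e_P)=1$. The probability is $r_w$.
\end{itemize}
These events are disjoint, since $e_P$ is the rank of a different vertex in each. In each of them $P$ is dangerous at time $e_P$, and $\chi_{y,z}(s_P)\ge\chi_{y,z}(e_P)=1$. Hence $b_P\ge2q_P+\sum_wr_w$.

\paragraph{How $Pw$ becomes dangerous.} If $Pw$ is ever dangerous, then $P$ is a query path and $w$ is alive at time $s_{Pw}=\pi(y)$. Since $\chi_{z,w}\le\chi_{y,z,w}$, Claim~\ref{cl:clock} applied to the vertex $y$ gives
\[
b_{Pw}\le\E\big[(D_P\,\alpha_w\,\chi_{y,z,w})(\pi(y))\big]=r_w .\qedhere
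\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Sum Claim~\ref{cl:evolution} over the finitely many paths $P$ that begin with $(a,b)$. The terms $b_P$ cancel for all paths with at least three vertices, leaving
\[
2\sum_Pq_P\le b_{(a,b)}\le\E[\chi_{a,b}(0)].
\]
If $P$ ends in $U$, then $\chi_{y,z}\equiv1$, so $P$ is a query path with probability at most $\E[D_P(\pi(y))]=q_P$.
\end{proof}

\section{Bounding the Number of Called Vertices}\label{sec:called}

From now on $U=\{v\}$. Let
\[
M=\E|C|,\qquad \cE=\sum_{\{a,b\}\in E}\E[\chi_{a,b}(0)].
\]
We first bound $M$ by a weighted count of induced paths starting at $v$. We then bound the second moment of this count by $1+\cE$.

For a sequence of vertices $(u_1,\dots,u_j)$, define
\[
\omega_{u_1,\dots,u_j}(t)=\int_{t>t_1>\dots>t_j>0}\ \prod_{i=1}^j\alpha_{u_i}(t_i)\ dt_1\cdots dt_j ,
\]
with $\omega\equiv1$ for the empty sequence.

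\begin{definition}[Path weights]
Let $R_v(t)$ be the sum of $\omega_{u_1,\dots,u_j}(t)$ over all induced paths $(v,u_1,\dots,u_j)$ with $j\ge0$. For a directed edge $(a,b)$, let $R_{(a,b)}(t)$ be the same sum over all induced paths $(a,b,u_1,\dots,u_j)$ with $j\ge0$.
\end{definition}

These processes are predictable, continuous, and equal to $1$ at time $0$. They are bounded by a deterministic polynomial in $t$, so all expectations below are finite. Differentiating, we get for all but finitely many $t$
\begin{equation}\label{eq:ode}
R_v'=\sum_{u\in N(v)}\alpha_uR_{(v,u)},
\qquad
0\le R_{(a,b)}'\le\sum_{c\in N(b)\setminus N[a]}\alpha_cR_{(b,c)} .
\end{equation}

\begin{claim}\label{cl:first-moment}
We have $M\le1+\Delta\big(\int\E[\alpha_vR_v^2]\,dt\big)^{1/2}$.
\end{claim}

\begin{proof}
Let $Y=\E\sum_{u\in C}\tau(u)$. For $z\ne v$, Claim~\ref{cl:clock} gives
\[
\Pr[z\in C]=\E[\chi_z(\pi(z))]\le\int\E[\chi_z]\,dt\le\sum_{u\in N(z)}\E\big[\one[u\in C]\,\tau(u)\big].
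\]
Hence $M\le1+\Delta Y$. It remains to bound $Y$.

\paragraph{First calls.} For each $u\in C$, record the call stack $(v,\dots,u)$ of the first call on $u$. Let $\cT$ be the set of these stacks. All calls on a vertex behave identically, so $\cT$ is closed under taking nonempty prefixes. Every $(u_0,\dots,u_j)\in\cT$ is an induced path. Indeed, if $u_i$ were adjacent to $u_l$ with $l\ge i+2$, then $u_i$ would have called $u_l$ before calling $u_{i+1}$, since $\pi(u_l)<\pi(u_{i+1})$.

\paragraph{Removing the last vertex.} Let $P$ be a path from $v$ to $u$, and let $Pz$ extend it. We show that for every predictable $W\ge0$,
\begin{equation}\label{eq:peel}
\E\Big[\one[Pz\in\cT]\int_0^{\tau(z)}W(t)\,dt\Big]
\le
\E\Big[\one[P\in\cT]\int_0^{\tau(u)}\!\!\int_0^s\alpha_z(t)W(t)\,dt\,ds\Big].
\end{equation}
Let $B(s)$ be the event that the cursor of some neighbor of $z$ reaches $s$, and that the call stack at the first such moment is $P$. Then $Pz\in\cT$ if and only if $B(\pi(z))$ holds. By Claim~\ref{cl:touch}, changing $\pi(z)$ within $[s,\infty)$ does not affect $B(s)$. Moreover, $B(s)$ implies $\tau(u)\ge s$. It also implies $P\in\cT$, because an earlier call on $u$ would have reached $s$ as well.

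Fix $t$, and apply Claim~\ref{cl:clock} to $H(s)=\one[s\ge t]\,\one[B(s)]\,\alpha_z(t)W(t)$. Since $\alpha_z(t)=1$ forces $\pi(z)\ge t$, we obtain
\[
\E\big[\one[Pz\in\cT]\,\alpha_z(t)W(t)\big]\le\int_t^\infty\E\big[\one[P\in\cT]\,\one[\tau(u)\ge s]\,\alpha_z(t)W(t)\big]\,ds .
\]
Integrating over $t$ proves~\eqref{eq:peel}.

\paragraph{Summing over paths.} Starting from $W\equiv1$, apply~\eqref{eq:peel} repeatedly to an induced path $P=(v,u_1,\dots,u_j)$, and write $u_0=v$. The result is
\[
\E\big[\one[P\in\cT]\,\tau(u_j)\big]\le\E\int_0^{\tau(v)}\omega_{u_1,\dots,u_j}(t)\,dt .
\]
Summing over $P$ gives $Y\le\int\E[\alpha_vR_v]\,dt$. Since $\int\E[\alpha_v]\,dt=\E[\tau(v)]\le1$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

We now turn to the quadratic potential $\sum_S\alpha_S\chi_SR_S^2$, where $S$ ranges over directed edges. By~\eqref{eq:ode}, it grows only along induced paths $(a,b,c)$. Each such path also provides two ways to lose potential: $c$ can eliminate the edge $(a,b)$, and $a$ can eliminate the edge $(b,c)$. These two losses cover the growth.

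\begin{theorem}\label{thm:energy}
We have $\int\E[\alpha_vR_v^2]\,dt\le1+\cE$.
\end{theorem}

\begin{proof}
For a directed edge $S=(a,b)$, also regarded as a set, and for $z\in N[S]$, let
\[
J(S,z)=\int\E\big[R_S^2\,\alpha_{S\cup\{z\}}\,\chi_{S\cup\{z\}}\big]\,dt .
\]
Write $J(S)$ for the common value of $J(S,a)$ and $J(S,b)$.

\paragraph{A single edge.} Since $\chi_S$ is nonincreasing and $R_S$ is nondecreasing,
\[
R_S(\tau(S))^2\,\chi_S(\tau(S))\le\chi_S(0)+\int2R_SR_S'\,\alpha_S\chi_S\,dt .
\]
Take expectations, and bound the left-hand side from below by Claim~\ref{cl:kill}. On the right-hand side use~\eqref{eq:ode}, together with $\chi_{a,b}\le\chi_{a,b,c}$ and $2R_{(a,b)}R_{(b,c)}\le R_{(a,b)}^2+R_{(b,c)}^2$. This gives
\begin{equation}\label{eq:edge}
2J(S)+\sum_{z\in N[S]\setminus S}J(S,z)\le\E[\chi_S(0)]+\sum_{c\in N(b)\setminus N[a]}\Big(J((a,b),c)+J((b,c),a)\Big).
\end{equation}

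\paragraph{All edges.} Sum~\eqref{eq:edge} over all directed edges. On the right, a term $J(S,z)$ appears once if $z\notin S$ is adjacent only to the head of $S$, and once if $z\notin S$ is adjacent only to the tail of $S$. It does not appear otherwise. All these terms also occur on the left. Cancelling them leaves $2\sum_SJ(S)\le2\cE$.

\paragraph{The root.} Sets containing $v$ are touched at every level. Claim~\ref{cl:kill} for $S=\{v\}$ and~\eqref{eq:ode} therefore give
\[
\sum_{z\in N[v]}\int\E[\alpha_{v,z}R_v^2]\,dt\le\E[R_v(\tau(v))^2]\le1+\sum_{u\in N(v)}\int\E\big[\alpha_{v,u}\big(R_v^2+R_{(v,u)}^2\big)\big]\,dt .
\]
After cancellation, $\int\E[\alpha_vR_v^2]\,dt\le1+\sum_{u\in N(v)}J((v,u))\le1+\cE$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every edge with a touched endpoint is incident to a neighbor of a called vertex, so $\cE\le\Delta^2M$. By Claim~\ref{cl:first-moment} and Theorem~\ref{thm:energy},
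\[
(M-1)^2\le\Delta^2(1+\Delta^2M),\qquad\text{that is,}\qquad M\le\Delta^4+2+\frac{\Delta^2-1}{M}.
\]
If $M\ge\Delta^2$, the last fraction is at most $1$. So $M\le\Delta^4+3$ in all cases. Summing Theorem~\ref{thm:local} over the directed edges, the expected number of recursive calls is at most $\cE\le\Delta^6+3\Delta^2$.
\end{proof}

On a tree we can run the same argument with called vertices in place of touched edges.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:trees}]
Root the tree at $v$. Calls go from parents to children, and no vertex is called twice, so the expected number of recursive calls is $M-1$. For $u\neq v$ with parent $a$, write $R_u=R_{(a,u)}$. Let $\kappa_u=\one[u\in C]$ and $J_u=\int\E[R_u^2\alpha_u\chi_u]\,dt$. In the sums below, $c$ ranges over the children of $u$. By~\eqref{eq:ode},
\[
\E[\kappa_uR_u(\tau(u))^2]\le\E[\kappa_u]+\sum_c\int\E\big[\kappa_u\alpha_{u,c}(R_u^2+R_c^2)\big]\,dt .
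\]
For a lower bound, split according to the vertex whose rank is $\tau(u)$, and use Claim~\ref{cl:clock}. The case $\tau(u)=\pi(u)$ contributes $J_u$, because $\kappa_u=\chi_u(\pi(u))$. The case $\tau(u)=\pi(c)$ contributes $\int\E[\kappa_u\alpha_{u,c}R_u^2]\,dt$, because on a tree $\kappa_u$ does not depend on $\pi(c)$.

Since $\kappa_u\alpha_u\le\chi_c$, comparing the two bounds gives $J_u\le\E[\kappa_u]+\sum_cJ_c$. Summing over $u$ yields $J_v\le M$. Claim~\ref{cl:first-moment} now gives $(M-1)^2\le\Delta^2M$, so $M\le\Delta^2+2$.
\end{proof}

\section{Constructing Expensive Vertices}\label{sec:lower}

In this section, ranks are uniform in $[0,1]$. As in~\cite{KMNT20}, we begin with an infinite regular tree and modify it near the root. Infinite graphs cause no difficulty. The expected number of rank-decreasing paths from a vertex is at most $e^\Delta$, so the recursion terminates almost surely. A finite execution is unchanged when the graph is restricted to a large enough ball around $v$. By Fatou's lemma, a lower bound on the expected cost therefore carries over to some finite ball, up to a factor of $2$.

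Let $d=2k+1$ be large, and put $\sigma=\sigma(t)=1+(d-1)t$. We use two gadgets, both of maximum degree at most $2d$:
\begin{itemize}
\item the infinite rooted $d$-ary tree;
\item the \emph{sibling graph}, obtained from this tree by joining every two vertices that have the same parent.
\end{itemize}
In either gadget, let $H_u$ be the subgraph induced by $u$ and its descendants. Let $\delta_u$ be the least rank of a child of $u$ in the greedy MIS of $H_u-u$, or $\infty$ if there is none. Let $K_u(t)$ be the number of calls, including the top one, made by $\RG(u,\pi)$ in $H_u$ when $\pi(u)$ is set to $t$. Both $\delta_u$ and $K_u$ depend only on the ranks of the proper descendants of $u$.

Call a vertex $c$ \emph{good} if $\pi(c)<\delta_c$. Suppose that $u$ calls its child $c$. All earlier siblings of $c$ have then returned \textsc{false}. So the call on $c$ runs as it would in $H_c$, except that in the sibling graph it also calls the siblings of rank less than $\min\{\pi(c),\delta_c\}$. It returns \textsc{true} exactly when $c$ is good. Thus, in both gadgets, $\delta_u$ is the least rank of a good child.

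Let $p(t)=\Pr[\delta_u>t]$, and let $q(t)$ be the probability that a given vertex is not a good vertex of rank less than $t$. Then $p=q^d$ and $q(t)=1-\int_0^tp$, so
\begin{equation}\label{eq:pq}
q=\sigma^{-1/(d-1)},\qquad p=q/\sigma,\qquad \nu:=-p'=d\,q^{d-1}p=d\,q/\sigma^2 .
\end{equation}

The root of a gadget is rarely alive at late times. Two additional layers compensate for this.

\begin{claim}\label{cl:amplify}
Suppose that a gadget satisfies $\E[K_u(t)]\ge c_0\sigma^\gamma$ on $[0,1]$, for constants $0<c_0\le1$ and $\gamma\ge1$. Then some graph of maximum degree at most $2d$ has a vertex of expected cost $\Omega(d^{\gamma+1})$. If the gadget is a tree, so is this graph.
\end{claim}

\begin{proof}
Form a \emph{branch} by joining a new vertex $w$ to the roots of $k$ disjoint copies of the gadget. Given $\pi(w)=t$, the vertex $w$ is in the MIS of its branch with probability $q(t)^k=\sigma^{-1/2}$. Overall, this has probability $\int_0^1\sigma^{-1/2}\,dt\le\sqrt{2/k}$. By independence of the copies, the expected number of calls at $w$ given $\pi(w)=t$ is
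\[
1+k\int_0^tq(s)^{k-1}\,\E[K_u(s)]\,ds\ \ge\ 1+c_0\,\frac{\sigma^{\gamma+1/2}-1}{2\gamma+1}\ \ge\ \frac{c_0\,\sigma^{\gamma+1/2}}{2\gamma+1}.
\]
Now join a new vertex $v$ to the top vertices of $\ell=\lfloor\sqrt{k/8}\rfloor$ disjoint branches. Fix one branch. Independently of it, with probability at least $1-\ell\sqrt{2/k}\ge1/2$, no other top vertex is in the MIS of its own branch. In that case $v$ calls the top vertex $w$ of the fixed branch whenever $\pi(w)<\pi(v)$. So the expected cost of $v$ is at least
\[
\frac\ell2\int_0^1(1-t)\,\frac{c_0\,\sigma^{\gamma+1/2}}{2\gamma+1}\,dt=\Omega(d^{\gamma+1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:trees}]
In the $d$-ary tree, $g(t)=\E[K_u(t)]$ satisfies $g(0)=1$ and $g'=d\,q^{d-1}g=dg/\sigma$. Hence $g=\sigma^{d/(d-1)}\ge\sigma$. Apply Claim~\ref{cl:amplify} with $\gamma=1$, taking the largest odd $d$ with $2d\le\Delta$.
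\end{proof}

By~\eqref{eq:pq}, the sibling edges do not change the survival probabilities. They do cause repeated calls, and we now show that these raise the exponent.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We show that in the sibling graph, for large $d$,
\begin{equation}\label{eq:goal}
\E[K_u(t)]\ge\sigma^{\beta-1}/16 .
\end{equation}
The theorem then follows from Claim~\ref{cl:amplify} with $\gamma=\beta-1$.

\paragraph{Chains of siblings.} A tuple $(c_1,\dots,c_i)$ of distinct children of $u$ is a \emph{chain below $t$} if
\[
t>\pi(c_1)>\delta_{c_1}>\pi(c_2)>\delta_{c_2}>\dots>\pi(c_i)>\delta_{c_i}.
\]
Its \emph{weight} is $K_{c_i}(\pi(c_i))$. No member of a chain is good. Let $\Sigma(t)$ be the total weight of all chains below $t$. Suppose that no child of rank less than $t$ is good. Unfolding the calls between siblings shows that the calls from $u$ to these children have total size $\Sigma(t)$.

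Let $s_i(t)$ be the expected weight of a fixed $i$-tuple, counted as $0$ if it is not a chain below $t$. Put
\[
S(t)=\sum_{i=1}^{d-1}(d-1)(d-2)\cdots(d-i)\,s_i(t),\qquad(\cK f)(t)=\int_0^t(t-r)\,\nu(r)f(r)\,dr .
\]
Conditioning on $\delta_{c_1}$, which has density $\nu$, gives $s_{i+1}=\cK s_i$. The children outside a fixed tuple are independent of it. So a fixed $i$-tuple contributes $s_iq^{d-i}\ge s_ip$ to $\E[\Sigma(t)\one[\delta_u>t]]$, and
\begin{equation}\label{eq:alive}
\E\big[K_u(t)\,\one[\delta_u>t]\big]\ge p(t)\,(1+S(t)).
\end{equation}

\paragraph{A recursive inequality for $S$.} Suppose that $\delta_u=r<t$ is the rank of the child $c$. Then $c$ calls all its earlier siblings again, so
\[
K_u(t)=1+2\Sigma(r)+K_c(r).
\]
There are $d$ choices of $c$. The conditions are that $\pi(c)=r<\delta_c$ and that none of the other $d-1$ children is good with rank less than $r$. Use independence as above for $\Sigma(r)$, and use~\eqref{eq:alive} for $K_c(r)$. We obtain
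\[
\E\big[K_u(t)\,\one[\delta_u<t]\big]\ge\int_0^td\,q^{d-1}\big(p\,(1+2S)+p\,(1+S)\big)\,dr=\int_0^t\nu\,(2+3S)\,dr .
\]
The left-hand side is $s_1'(t)$. Therefore $s_1\ge\cK(2+3S)$, and $s_i\ge\cK^i(2+3S)$ for all $i\le d-1$. With $m=\lfloor\sqrt d\rfloor$ and $\cL=(d-m)\cK$, this gives
\[
S\ge\sum_{i=1}^m\cL^i(2+3S).
\]
Substitute this inequality into itself repeatedly. Since $2+3\sum_{i=1}^{j-1}2\cdot4^{i-1}=2\cdot4^{j-1}$, induction gives $S\ge\sum_{j=1}^m2\cdot4^{j-1}\cL^j1$. Hence
\begin{equation}\label{eq:series}
1+S\ge\frac12\sum_{j=0}^m(4\cL)^j1 .
\end{equation}

\paragraph{Evaluating the series.} Use $\sigma\in[1,d]$ as the variable. By~\eqref{eq:pq}, for $f\ge0$ we have $\cL f\ge\lambda\cM f$, where
\[
(\cM f)(\sigma)=\int_1^\sigma\frac{\sigma-\rho}{\rho^2}f(\rho)\,d\rho,\qquad\lambda=(1-m/d)\,d^{-1/(d-1)}=1-O(d^{-1/2}).
\]
By induction, $\cM^j1\le\sigma(\ln\sigma)^j/j!$. So the series $F=\sum_{j\ge0}(4\lambda\cM)^j1$ converges, and its terms with $j>m$ sum to $o(1)$, uniformly on $[1,d]$. The function $F$ solves $\sigma^2F''=4\lambda F$ with $F(1)=1$ and $F'(1)=0$. Thus
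\[
F=\frac{\beta_+\sigma^{\beta_-}-\beta_-\sigma^{\beta_+}}{\beta_+-\beta_-},\qquad\beta_\pm=\frac{1\pm\sqrt{1+16\lambda}}{2}.
\]
Here $\beta_+=\beta-O(d^{-1/2})$, and $-\beta_-/(\beta_+-\beta_-)>1/3$ for large $d$. Hence $F\ge(1-o(1))\sigma^\beta/3$ on $[1,d]$, and~\eqref{eq:series} gives $1+S\ge\sigma^\beta/8$. Since $p\ge1/(2\sigma)$, inequality~\eqref{eq:alive} now implies~\eqref{eq:goal}.
\end{proof}

\end{document}
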